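# The Joyce–Lee–Tsui translators are singularity models of almost calibrated Lagrangian mean curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Joyce, Lee and Tsui constructed almost calibrated Lagrangian translating solitons in $\mathbb C^n$ and asked whether they can arise as blow-ups of finite-time singularities. We prove that every one of them does, in every dimension $n\ge2$. The flow starts from a closed, almost calibrated, immersed Lagrangian in a flat Calabi–Yau torus. It has one singular point, where the tangent flow is unique and consists of two planes of different phases meeting along a line. All its Type II blow-ups are the prescribed translator. In particular, the "teardrop" singularities predicted by Joyce exist.

## 1. Introduction

### The solitons

For $\alpha\in\mathbb R^m$ put $\delta(\alpha)=\frac\pi2-\sum_j\alpha_j$, and let $\mathcal A_m=\{\alpha:\alpha_j>0,\ \delta(\alpha)>0\}$. By [JLT, Theorems C and D], each $\alpha\in\mathcal A_m$ determines numbers $a_1,\dots,a_m>0$, depending smoothly on $\alpha$, such that the functions
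$$P(s)=\frac{e^{s^2}\prod_k(1+a_ks^2)-1}{s^2},\qquad \varphi_j(s)=\int_0^s\frac{d\sigma}{(a_j^{-1}+\sigma^2)\sqrt{P(\sigma)}}$$
satisfy $\varphi_j(\infty)=\alpha_j$. Put
$$w_j=\sqrt{a_j^{-1}+s^2}\,e^{i\varphi_j},\qquad \vartheta=\sum_j\varphi_j+\arg(s+iP^{-1/2})-\frac\pi2 .$$
Then $\vartheta$ is odd, $\vartheta'=-P^{-1/2}$, and $\vartheta(\infty)=-\delta(\alpha)$.

The principal examples of [JLT] are the self-expanders ($m=n$)
$$E_\alpha=\{(\zeta_1w_1(s),\dots,\zeta_nw_n(s)):\ \zeta\in S^{n-1},\ s\in\mathbb R\}$$
and the translators of their Corollary I ($m=n-1$)
$$\Sigma_\alpha=\Big\{\big(\zeta_1w_1(s),\dots,\zeta_{n-1}w_{n-1}(s),\ \tfrac12(s^2-|\zeta|^2)-i\vartheta(s)\big):\ \zeta\in\mathbb R^{n-1},\ s\in\mathbb R\Big\}.$$
Both are properly embedded Lagrangians whose Lagrangian angle is $\vartheta$, up to a constant. The angle has oscillation $2\delta(\alpha)<\pi$, which can be arbitrarily small. The family $\Sigma_\alpha+te_n$ is a mean curvature flow.

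Joyce, Lee and Tsui compare $\Sigma_\alpha$ with the cigar soliton of Ricci flow and ask [JLT, Question 3.4]:

> Can the translating solitons with small Lagrangian angle oscillation in Corollary I arise as blow-ups of finite time singularities for Lagrangian mean curvature flow, particularly when $n=2$?

### Previous results

Much is known about the uniqueness of these solitons. The expanders were characterized by Lotay–Neves [LN] and Imagi–Joyce–Oliveira dos Santos [IJO]. Lotay–Schulze–Székelyhidi [LSS] proved that an exact, almost calibrated ancient flow is a translator if it has a blow-down consisting of two planes of different phases meeting along a line. H. Yuan [HY] recently characterized $\Sigma_\alpha$ by its two-plane blow-down among exact, almost calibrated, embedded translators, with an extra hypothesis when $n\ge4$.

Almost calibrated flows have no Type I singularities [Wa], and their tangent flows are unions of special Lagrangian cones [Ne]. Singularities have been constructed by Neves [Ne], Wood [Wo], Lotay–Oliveira [LO], Székelyhidi [Sz] and Stolarski–Su [SS]. To my knowledge, every Type II blow-up identified so far in an almost calibrated flow is special Lagrangian.

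Joyce [Jo, Conjecture 3.33] predicted a different kind of singularity, caused by the collapse of a holomorphic teardrop. Its tangent flow should be two planes meeting along a line. Székelyhidi [Sz, §1] calls these *teardrop singularities* and records their existence as open.

### The result

Let $F_t:M\to X$, $0\le t<T$, be a mean curvature flow of a closed manifold. Suppose that $t_i\to T$ and $r_i=|A|(p_i,t_i)^{-1}\to0$. Suppose also that for each $\tau>0$, $r_i|A|$ is bounded on $M\times[t_i-\tau r_i^2,t_i]$ independently of $i$. We call any pointed limit of the flows rescaled by $r_i^{-1}$ about $(p_i,t_i)$ a *blow-up limit*. This includes the limits given by Hamilton's Type II procedure.

**Theorem.** *Let $n\ge2$, $\alpha\in\mathcal A_{n-1}$ and $\varepsilon_0>0$. There are a flat torus $X=\mathbb C^n/\Lambda$ and a smooth, almost calibrated Lagrangian immersion $F_0:M=T^n\#T^n\to X$, with angle oscillation less than $2\delta(\alpha)+\varepsilon_0$, whose mean curvature flow has a finite maximal time $T$ and the following properties.*

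1. *There is exactly one singular point $z_*$ at time $T$. The tangent flow there is unique. It is the multiplicity-one union of*
$$\Pi_\alpha=e^{i\alpha_1}\mathbb R\times\dots\times e^{i\alpha_{n-1}}\mathbb R\times\mathbb R$$
*and its complex conjugate. These planes meet along a line, and their phases differ by $2\delta(\alpha)$.*

2. *There is $p_*\in M$ with $F_t(p_*)\to z_*$ such that $k(t)=|H|(p_*,t)$ satisfies $(T-t)k(t)^2\to\infty$, and*
$$k(t)\big(F_{t+\tau/k(t)^2}(M)-F_t(p_*)\big)\longrightarrow\Sigma_\alpha+\tau e_n\qquad\text{as }t\to T.$$
*The convergence is smooth, with multiplicity one, on compact subsets of $\mathbb C^n\times\mathbb R$. No subsequence is needed.*

3. *Every blow-up limit is the flow $\Sigma_\alpha+\tau e_n$, up to translation, dilation and the reflection $z_n\mapsto-z_n$.*

This strengthens Corollary I of [JLT] from the existence of the solitons to their occurrence as singularity models. It answers Question 3.4 affirmatively for the whole family. The oscillation bound is optimal up to $\varepsilon_0$, since the oscillation does not increase along the flow. Lifting to $\mathbb C^n$ gives complete periodic examples there.

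The examples are immersed and have a finite symmetry group. We do not prove stability under non-symmetric perturbations, or the Floer-theoretic parts of Joyce's conjecture.

### Method

We use Lagrangians invariant under complex conjugation. The main observation is that, in a suitable class preserved by the flow, half of such a Lagrangian is the graph of a solution of a uniformly parabolic *obstacle problem*. The real locus is the free boundary. We force two parts of the free boundary to collide and classify the blow-ups. Brouwer's theorem then lets us prescribe the limiting angles.

Several ingredients come from earlier work. The rotated coordinates are the Lewy–Yuan rotation [Yu]. The preserved angle condition is related to two-convexity [TTW]. The nondegeneracy estimate and Lemma 5.1 adapt arguments of Caffarelli [Ca]. Recognizing a translator by comparing a height function with the Lagrangian angle is an idea of [LSS].

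We use the standard short-time theory of the flow, including smooth dependence on the data and preservation of the Lagrangian condition. We also use Huisken's weighted monotonicity formula [Hu] and White's local regularity theorem [Wh], by which Gaussian density ratios close to one give local curvature bounds. We do not use the classification theorems quoted above.

## 2. Potentials

Write $z=x+iy$ and $\xi=(\xi',\xi_n)=(x+y)/\sqrt2$. Subscripts $j,k,n,t$ on potentials denote derivatives. The *graph* of a function $v(\xi)$ is the Lagrangian parametrized by
$$Z_v(\xi)=e^{i\pi/4}\big(\xi+i(Dv-\xi)\big),\qquad\text{that is,}\qquad x=\sqrt2\,\xi-\frac{Dv}{\sqrt2},\quad y=\frac{Dv}{\sqrt2}.$$

For $\phi\in(-\frac\pi4,\frac{3\pi}4)$ put $\mu(\phi)=1+\tan(\phi-\frac\pi4)$. This function is increasing, with $\mu(0)=0$ and $\mu(\frac\pi2)=2$. On a graph, $z_j\in e^{i\phi}\mathbb R$ means $v_j=\mu(\phi)\xi_j$.

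Write the eigenvalues of $D^2v$ as $\mu(\phi_j)$. The tangent plane is spanned by the corresponding real eigenvectors multiplied by $e^{i\phi_j}$. We normalize the Lagrangian angle as
$$\theta=G(D^2v):=\sum_j\phi_j-\frac\pi2 .$$
Put $Q_\beta=\frac12\sum_j\mu(\beta_j)\xi_j^2$, so that $G(D^2Q_\beta)=-\delta(\beta)$. If $\beta\in\mathbb R^{n-1}$, we set $\beta_n=0$.

Let $W=D^2v-I$, with eigenvalues $\lambda_j=\tan(\phi_j-\frac\pi4)$. The induced metric is $g=I+W^2$. Up to adding a function of time to $v$, mean curvature flow of graphs is the equation
$$v_t=G(D^2v).\tag{2.1}$$
Its linearization $\mathcal H=\partial_t-g^{kl}\partial_k\partial_l$ is the heat operator of the flow. It annihilates $\xi_j$, $v_j$ and $v_t$. If all $|\lambda_j|\le\frac32$, then $\frac14I\le g^{-1}\le I$.

For $v\ge0$, the *double* $\mathcal D(v)$ is the graph of $v$ over the closure of $\{v>0\}$, together with its complex conjugate. For example, if $|e|=1$, then $\mathcal D((e\cdot\xi)_+^2)$ is the plane $e^\perp\oplus i\mathbb Re$, with multiplicity one.

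**Lemma 2.1.** *Let $v$ solve (2.1), let $f$ be smooth, and put $\chi(\lambda)=(1+\lambda^2)f'(\lambda)$. At a point where $W$ is diagonal,*
$$\mathcal H\operatorname{tr}f(W)=-\sum_{i,j,k}(1+\lambda_i\lambda_j)\,\chi[\lambda_i,\lambda_j]\,A_{ijk}^2 .$$
*Here $\chi[\cdot,\cdot]$ is the divided difference, and $A_{ijk}$ are the orthonormal components of the second fundamental form.*

*Proof.* With $g_i=1+\lambda_i^2$ we have $A_{ijk}^2=v_{ijk}^2/(g_ig_jg_k)$. The second derivative of $\operatorname{tr}f(W)$ in a symmetric direction $B$ is $\sum f'[\lambda_i,\lambda_j]B_{ij}^2$. Differentiating (2.1) twice therefore gives
$$\mathcal HW_{ii}=-g_i\sum_{j,k}(\lambda_j+\lambda_k)A_{ijk}^2.$$
Write $\chi_i=\chi(\lambda_i)$. By the chain rule and the symmetry of $A$,
$$\mathcal H\operatorname{tr}f(W)=-\sum_{i,j,k}\Big(\lambda_j\chi_i+\lambda_i\chi_j+\frac{g_j\chi_i-g_i\chi_j}{\lambda_i-\lambda_j}\Big)A_{ijk}^2,$$
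where the quotient is interpreted as a limit if $\lambda_i=\lambda_j$. The bracket equals $(1+\lambda_i\lambda_j)\chi[\lambda_i,\lambda_j]$. ∎

Fix a point, and let $I$ be the set of indices belonging to one eigenvalue there. Take $f=\frac\pi4+\arctan$ near that eigenvalue and $f=0$ near the others. Then $\sum_{i\in I}\phi_i$ is smooth near the point, and at the point
$$\mathcal H\sum_{i\in I}\phi_i=-2\sum_{i\in I,\ j\notin I}\ \sum_k\cot(\phi_i-\phi_j)A_{ijk}^2.\tag{2.2}$$

**Lemma 2.2** (compare [NY]). *If $v$ is a smooth solution of (2.1) on $B_r\times(-r^2,0]$ with all $|\lambda_j|\le\frac32$, then $|D^kv(0,0)|\le C(n,k)r^{2-k}$ for $k\ge3$.*

*Proof.* By Schauder theory it suffices to treat $k=3$. If the estimate fails, point-picking gives an entire ancient solution with $|\lambda_j|\le\frac32$, bounded curvature, and $A(0,0)\ne0$. By Lemma 2.1, the bounded nonnegative function $b=\frac12\log\det g$ satisfies
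$$\mathcal Hb=-\sum\Big(1+\tfrac13(\lambda_i\lambda_j+\lambda_j\lambda_k+\lambda_k\lambda_i)\Big)A_{ijk}^2\le-\tfrac14|A|^2 .$$

Let $\Phi$ be the backward heat kernel centred at the point of the flow over $(0,0)$. Huisken's formula with weight $b$ gives $\int_{-\infty}^0\int|A|^2\Phi<\infty$. Hence $|t_l|\int|A|^2\Phi\to0$ along some times $t_l\to-\infty$.

Rescale these time slices by $|t_l|^{-1/2}$. By the Poincaré inequality, their Hessians subconverge in $L^2_{\rm loc}$ to a constant matrix. The limit of their Gaussian areas is therefore at most one. The equality case of the monotonicity formula forces the flow to be flat, a contradiction. ∎

The solitons are themselves doubles.

**Lemma 2.3.**

(a) *For $\alpha\in\mathcal A_n$ we have $E_\alpha=\mathcal D(U)$. Here $U\ge0$ is $C^{1,1}$, is even in each variable, and vanishes exactly on a solid ellipsoid. Outside the ellipsoid it is smooth, and*
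$$0\le D^2U\le2I,\qquad 0\le \xi_jU_j\le\mu(\alpha_j)\xi_j^2,\qquad-\delta(\alpha)\le G(D^2U)\le0 .$$
*At infinity, $U-Q_\alpha$ tends to a constant, its first two derivatives tend to zero, and $U_j/\xi_j\to\mu(\alpha_j)$. These limits are locally uniform in $\alpha$.*

(b) *For $\alpha\in\mathcal A_{n-1}$ we have $\Sigma_\alpha=\mathcal D(\hat V)$. Here $\hat V\ge0$ is $C^{1,1}$, satisfies $0\le D^2\hat V\le2I$, and vanishes exactly on a solid paraboloid. Outside the paraboloid, $G(D^2\hat V)+\hat V_n/\sqrt2=0$. As $\xi_n\to+\infty$, the function $\hat V-Q_\alpha-\sqrt2\,\delta(\alpha)\xi_n$ tends to a constant, uniformly in $\xi'$.*

*Proof.* Conjugation acts by $s\mapsto-s$, so consider $s>0$. There
$$0<\arg w_j'=\varphi_j+\arg(s+iP^{-1/2})\le\vartheta+\tfrac\pi2<\tfrac\pi2 .$$
Thus $\rho_j=\operatorname{Re}w_j$ has positive derivative, and it tends to infinity. The relation
$$\sum_j\frac{x_j^2}{\rho_j(s)^2}=1\quad\text{in (a)},\qquad 2x_n=s^2-\sum_{j<n}\frac{x_j^2}{\rho_j(s)^2}\quad\text{in (b)}$$
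therefore defines $s>0$ as a smooth function of $x$ outside a solid ellipsoid or paraboloid. For $j\le m$, the derivative $\partial s/\partial x_j$ has the sign of $x_j$. In (b) we also have $\partial s/\partial x_n>0$.

We have $y_j=x_j\tan\varphi_j(s)$ for $j\le m$, and $y_n=-\vartheta(s)$ in (b). So $\partial y/\partial x$ is a nonnegative diagonal matrix plus a matrix of rank at most one with nonnegative trace. It is symmetric by the Lagrangian condition, and hence nonnegative.

Extended by zero over the solid quadric, $y$ is thus the gradient of a convex $C^1$ function $\Psi(x)\ge0$ that vanishes exactly there. Consequently $x\mapsto(x+D\Psi)/\sqrt2$ is a homeomorphism of $\mathbb R^n$. The required potential is $\Psi+\frac12|y|^2$, regarded as a function of $\xi$. Its angles $\phi_j$ lie in $[0,\frac\pi2]$, and $G=\vartheta(s)$, since both are Lagrangian angles that vanish at $s=0$.

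For $j\le m$, the $j$th derivative of the potential is $\mu(\varphi_j(s))\xi_j$. In (b), also $\hat V_n=-\sqrt2\,\vartheta(s)$. The quantities $\alpha_j-\varphi_j$, $\varphi_j'$ and $\vartheta+\delta(\alpha)$ are $O(e^{-s^2/2})$.

In (a), $s$ is comparable to $|\xi|$ at infinity and has bounded gradient there, which gives the asymptotics. In (b), $s^2/2\ge x_n\ge\sqrt2\xi_n-\delta(\alpha)$. Hence $\hat V_n-\sqrt2\delta(\alpha)$ decays exponentially in $\xi_n$, uniformly in $\xi'$. So $\hat V-\sqrt2\delta(\alpha)\xi_n$ converges uniformly to a function of $\xi'$, whose gradient is $DQ_\alpha$. ∎

## 3. The flows

Denote the angle vector prescribed in the Theorem by $\alpha^0$. We construct a flow for each $\alpha$ in the cube
$$\mathcal B=\{\alpha\in\mathbb R^{n-1}:|\alpha_j-\alpha_j^0|\le n\varepsilon\}.$$
Put $\alpha_n=0$ and $\gamma_j=\alpha_j+\varepsilon$ for $1\le j\le n$. Fix $\varepsilon>0$ so small that $2n^2\varepsilon<\varepsilon_0$ and, throughout $\mathcal B$,
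$$\alpha_j>n\varepsilon\ \ (j<n),\qquad\delta(\gamma)\ge\varepsilon,\qquad-\tfrac12\le\mu(-\varepsilon)\le-2\mu(\varepsilon/4).\tag{3.1}$$

### Initial data

Let $U$ be the potential of $E_{\alpha^*}$, where $\alpha^*=(\alpha_1,\dots,\alpha_{n-1},\varepsilon/4)$. Use a radial cutoff to obtain $\tilde U$ equal to $U$ on $B_R$ and to $Q_{\alpha^*}+\lim(U-Q_{\alpha^*})$ outside $B_{2R}$. For large $R$, independent of $\alpha$, the quantities $D^2\tilde U$ and $\tilde U_j/\xi_j$ on the annulus are as close as we wish to their values for $Q_{\alpha^*}$.

Put $\mu_0=\mu(\varepsilon/4)$. Choose a smooth, even, $2$-periodic function $\psi$ such that
$$\psi(s)=\tfrac12\mu_0s^2\ \text{ for }|s|\le\tfrac12,\qquad\psi'\ge0\ \text{ on }[0,1],\qquad-2\mu_0\le\psi''\le\mu_0 .$$
On $[-1,1]^n$ define
$$v(\xi,0)=(4R)^{-2}\tilde U(4R\xi)+\psi(\xi_n)-\tfrac12\mu_0\xi_n^2 .$$
Outside $B_{1/2}$ this equals $Q_\alpha+\psi(\xi_n)+\text{const}$. Its zero set is an ellipsoid $K_0$. By Lemma 2.3 and (3.1), the following hold outside $K_0$ at $t=0$:
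$$-\varepsilon\le\phi_j\le\tfrac\pi2,\qquad\phi_{\max}-\phi_{\min}\le\tfrac\pi2,\tag{3.2}$$
$$-\delta(\alpha)-\varepsilon\le G(D^2v)\le0,\tag{3.3}$$
$$0\le v_j\le\mu(\gamma_j)\xi_j\quad\text{where }0\le\xi_j\le1 .\tag{3.4}$$
Note that (3.2) implies $|\lambda_j|\le\frac32$ and $\|D^2v\|\le2$.

Let $\omega_j=\sqrt2+e^{3\pi i/4}\mu(\alpha_j)$. Then $\arg\omega_j=\alpha_j$, $\operatorname{Re}\omega_j\le\sqrt2$ and $\omega_n=\sqrt2$. Define $\Lambda=\bigoplus_j\Lambda_j$ by
$$\Lambda_j=2\omega_j\mathbb Z+2\bar\omega_j\mathbb Z\quad(j<n),\qquad\Lambda_n=2\sqrt2(\mathbb Z+i\mathbb Z).$$
The graph of $v(\cdot,0)$ closes up to an immersion of $M^+=(\mathbb R^n/2\mathbb Z^n)\setminus\operatorname{int}K_0$ into $X=\mathbb C^n/\Lambda$. We write $p_1,\dots,p_n$ for the coordinates on the fixed manifold $M^+$.

Gluing this graph to its conjugate along $\Gamma=\partial M^+$ gives $F_0:M=T^n\#T^n\to X$. It is smooth along $\Gamma$, because there it is a dilate of $E_{\alpha^*}$. The angle $\theta$ extends to $M$ as a smooth function that is odd under conjugation. By (3.3), its oscillation is less than both $\pi$ and $2\delta(\alpha^0)+\varepsilon_0$.

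The construction depends smoothly on $\alpha$. We may regard it as a smooth family of immersions of a fixed manifold into a fixed torus with a varying flat metric.

### The structure is preserved

Let $F_t$, $0\le t<T=T(\alpha)$, be the maximal smooth flow.

**Proposition 3.1.** *For $t<T$, the immersion $F_t$ parametrizes $\mathcal D(v(\cdot,t))$, where $v(\cdot,t)\ge0$ is $C^{1,1}$ on $[-1,1]^n$ and even in each variable. Its zero set is a smooth star-shaped domain $K_t\subset(-1,1)^n$ that increases with $t$.*

*On $\{v>0\}$, the function $v$ is smooth up to the boundary and satisfies (2.1) and (3.2)–(3.4). The function $v_t$ is locally Lipschitz and vanishes on $K_t$. Finally,*
$$T-t\le v(e_n,t)/\varepsilon.\tag{3.5}$$

*Proof.* **Step 1: coordinate functions.** By uniqueness, the flow is equivariant under conjugation and under each reflection $z_j\mapsto-z_j$. On $M_j^+=M^+\cap\{0\le p_j\le1\}$, lift the $j$th component of $F_t$ to a function $z_j$, continuously in $t$. By symmetry and the discreteness of $\Lambda_j$,
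$$z_j=0\text{ on }\{p_j=0\},\qquad z_j=\omega_j\text{ on }\{p_j=1\},\qquad y_j=0\text{ on }\Gamma .$$

The function $x_j$ extends evenly to the double of $M_j^+$ across $\Gamma$, and solves the heat equation there. Initially $0\le x_j\le\operatorname{Re}\omega_j$, because $v_{jj}\le2$. The strong maximum principle gives
$$0<x_j<\operatorname{Re}\omega_j\qquad\text{where }0<p_j<1,\ t>0.\tag{3.6}$$
This includes points of $\Gamma$. The maximum principle on $M_j^+$ now gives
$$0\le y_j\le x_j\tan\gamma_j,\qquad0\le\xi_j\le1,\tag{3.7}$$
since these inequalities hold initially and on the boundary. Moreover, $y_j>0$ in the interior of $M_j^+$ for $t>0$.

**Step 2: the real locus.** At $p\in\Gamma$, conjugation symmetry shows that the unit conormal pointing into $M^+$ is $i\nu$ with $\nu$ real. By the Lagrangian condition, $\nu$ is normal to $F_t(\Gamma)\subset\mathbb R^n$. So the angles at $p$ are $(\frac\pi2,0,\dots,0)$, and $\theta(p)=0$.

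If $p_j>0$, then $x_j>0$ and $\nu_j\ge0$, by (3.6) and (3.7). If $p_j=0$, then $\nu_j=0$ by symmetry. Using the reflections, we obtain $x\cdot\nu>0$ on all of $\Gamma$.

Radial projection $\Gamma\to S^{n-1}$ is thus a local diffeomorphism. By continuity in $t$ it has degree one. Hence $\xi(\Gamma)$ bounds a smooth star-shaped domain $K_t$ with outward normal $\nu$. By (3.6), $K_t\subset(-1,1)^n$.

**Step 3: the angles.** Consider a compact time interval starting at $0$ on which $\xi:M^+\to\mathbb R^n/2\mathbb Z^n$ is an immersion. Then $M^+$ is locally a graph, and the $\phi_j$ are defined. The function $\sigma=\phi_{\max}-\phi_{\min}-\frac\pi2$ is nonpositive initially and vanishes on $\Gamma$. By compactness, $\sup\sigma<\frac\pi2$.

Suppose $e^{-Ct}\sigma$ has a positive maximum. Near that point, replace $\phi_{\max}$ and $\phi_{\min}$ by the averages of the angles that coincide with them at the point. This gives a smooth function $\tilde\sigma\le\sigma$ with equality at the point. By (2.2), $\mathcal H\tilde\sigma\le4|A|^2\tan\sigma$ there. This is impossible for large $C$, so $\sigma\le0$.

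Now (2.2) shows in the same way that $\phi_{\max}$ obeys the maximum principle and $\phi_{\min}$ the minimum principle. This proves (3.2). That bound keeps $d\xi$ uniformly nonsingular, so it holds on all of $[0,T)$. The maximum principle for $\theta$ gives (3.3).

**Step 4: the potential.** Since $d\xi(i\nu)=\nu/\sqrt2$, the map $\xi$ sends a collar of $\Gamma$ to the outside of $K_t$. Capping $M^+$ with $K_t$ therefore gives a covering of $\mathbb R^n/2\mathbb Z^n$. It has degree one, by continuity in $t$. So $M^+$ is a graph over the complement of $\operatorname{int}K_t$.

The form $\sqrt2\,y\cdot d\xi$, extended by zero over $K_t$, is Lipschitz and closed on the cube. Let $v$ be its primitive that vanishes on $K_t$. Then (3.7) gives (3.4). At $\partial K_t$ the exterior Hessian is $2\nu\otimes\nu$. Since $v$ is radially nondecreasing, it is positive outside $K_t$.

Outside $K_t$, the function $v_t-G(D^2v)$ is constant in space. On $\partial K_t$ both terms vanish, the first because $v=|Dv|=0$ there. This proves (2.1) and the assertions about $v_t$. By (3.3), $v_t\le0$, so $K_t$ increases.

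**Step 5: finite time.** By symmetry, $D^2v(e_n,t)$ is diagonal. By (3.4), its entries satisfy $v_{jj}\le\mu(\gamma_j)$ for $j<n$ and $v_{nn}\le0$. Hence $v_t(e_n,t)\le-\delta(\gamma)\le-\varepsilon$. Since $v(e_n,t)>0$ for all $t<T$, (3.5) follows. ∎

Extend $v$ periodically in $\xi_n$ to the slab $[-1,1]^{n-1}\times\mathbb R$, and continuously to $t=T$. Its zero set stays a fixed distance from the sides of the slab, because $|v_j|=\mu(\alpha_j)>0$ on $\{|\xi_j|=1\}$ for $j<n$. We have
$$\|D^2v\|\le2,\qquad-\tfrac\pi2\le v_t\le0,\qquad|Dv|^2\le4v.\tag{3.8}$$
The last inequality follows from $v(\xi-\frac12Dv)\ge0$; this point lies in the slab by (3.4).

Put $z_*=\sqrt2e_n\in X$. By (3.6), (3.7) and the choice of $\Lambda$, the only points of the flow near $z_*$ are those of the double over a neighbourhood of $\xi=e_n$.

## 4. Limit solutions

Take $r_i\to0$, times $t_i\le T$ with $t_i\to T$, and points $\xi^i\to\xi^\infty$ with $v(\xi^i,t_i)=0$. By (3.8), a subsequence of
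$$v^i(\xi,t)=r_i^{-2}v(\xi^i+r_i\xi,\ t_i+r_i^2t)$$
converges locally uniformly on $\mathbb R^n\times(-\infty,0]$, together with its spatial gradient. We call the limit $u$ a *limit solution based at* $\xi^\infty$. It is a *tangent solution* if $(\xi^i,t_i)=(\xi^\infty,T)$ for all $i$.

A limit solution satisfies (3.8) and $u(0,0)=0$. By Lemma 2.2, the convergence is smooth on $\{u>0\}$.

Write $S_Ru(\xi,t)=R^{-2}u(R\xi,R^2t)$ and $\mathcal C_R=\bar B_R\times[-R^2,0]$. A *blow-down* of $u$ is a limit of $S_{R_k}u$ with $R_k\to\infty$. By a diagonal argument, it is a limit solution with the same base point.

After passing to a subsequence, (3.4) shows that each coordinate direction $j$ has one of two types.

* **Monotone:** $\operatorname{dist}(\xi_j^i,\mathbb Z)/r_i\to\infty$. Then $u_j$ does not change sign.
* **Even:** $\xi^\infty_j$ is an integer and $(\xi_j^\infty-\xi^i_j)/r_i\to c_j\in\mathbb R$. Then $u$ is even about $\{\xi_j=c_j\}$, and $u_j/(\xi_j-c_j)\le\mu(\gamma_j)$. If $j<n$, then $\xi_j^\infty=0$ and this quotient is nonnegative. If $j=n$ and $\xi_n^\infty$ is odd, the quotient is nonpositive.

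By (3.1) and (3.3), the largest eigenvalue of $D^2v$ exceeds $2c_0:=\mu(\varepsilon/2)$ on $\{v>0\}$. So $v-c_0|\xi-\xi^0|^2$ has no spatial local maximum in that set. For balls in the slab, this gives *nondegeneracy*:
$$\sup_{B_r(\xi^0)}v(\cdot,t)\ge c_0r^2\qquad\text{if }\xi^0\in\overline{\{v(\cdot,t)>0\}}.\tag{4.1}$$

**Lemma 4.1.** *Suppose a limit solution $u$ is $(e\cdot\xi)_+^2$ with $|e|=1$, or is obtained from $\hat V(\xi-te_n/\sqrt2)$ by translation, rescaling and reflection. Then $\mathcal D(v^i)\to\mathcal D(u)$ smoothly with multiplicity one, with local curvature bounds that are uniform up to time $0$.*

*Proof.* At each time, the boundary of $\{u>0\}$ has measure zero. By (4.1), $v^i$ eventually vanishes on compact subsets of the interior of $\{u=0\}$. On $\{u>0\}$ the convergence is smooth, and all the graphs are uniformly Lipschitz.

So the area measures of the doubles converge to that of $\mathcal D(u)$ with multiplicity one, locally uniformly in time, and their area ratios are bounded. The limit is a smooth embedded flow. At a sufficiently small fixed scale, the Gaussian density ratios with centres in a given compact set are therefore eventually below White's threshold. His theorem gives the conclusion. ∎

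**Lemma 4.2.** *Every tangent solution, and every blow-down of a limit solution, is one of the following:*

* *zero;*
* *a half-space solution $(e\cdot\xi)_+^2$ with $|e|=1$;*
* *a pair solution $Q_\beta+\delta(\beta)|t|$, with $\beta\in\mathcal A_{n-1}$, $|\beta_j-\alpha_j|\le n\varepsilon$ and $\delta(\beta)\ge\varepsilon$.*

*In the last case the base point is $se_n$ with $s\notin2\mathbb Z$.*

*Proof.* **Homogeneity.** Lift the flow to a periodic flow in $\mathbb C^n$. Let $\Phi$ be the backward heat kernel centred at $(z^i,t_i)$, where $z^i=\sqrt2\xi^i$. Huisken's formula with weight $1+\theta^2$, together with $|\nabla\theta|=|H|$, gives
$$\int_0^{t_i}\!\!\int\Big(|H|^2+\frac{|(z-z^i)^\perp|^2}{(t_i-t)^2}\Big)\Phi\le C,$$
with $C$ independent of $i$.

On the graph $Z$ of $v^i$ we have $\langle JZ,\partial_kZ\rangle=(D^2v^i\,\xi-Dv^i)_k$ and $|Dv^i_t|\le2|H|$. By (3.8) and $|\lambda_j|\le\frac32$, also $|Z|^2\le4|\xi|^2+C|t|$. Hence the scale-invariant integral
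$$\mathcal E(u)=\iint\Big(|Du_t|^2+\frac{|D^2u\,\xi-Du|^2}{t^2}\Big)|t|^{-n/2}e^{-|\xi|^2/|t|}\,d\xi\,dt$$
is uniformly bounded for $u=v^i$, taken over the domain of $v^i$. Here we used that the integrand vanishes almost everywhere on the zero set. By weak lower semicontinuity, $\mathcal E$ is finite for every limit solution.

Under blow-up at a fixed point, or under blow-down, the part of this finite integral over a fixed compact subset of $\{t<0\}$ tends to zero. The solution $u$ in the lemma therefore satisfies $Du_t=0$ and $D(\xi\cdot Du-2u)=0$. So
$$u=q(\xi)+c(t),$$
where $q\ge0$ is homogeneous of degree two, and $c\ge0$ is nonincreasing with $c(0)=0$. By homogeneity, the symmetry and the inequalities in each even direction hold with $c_j=0$.

**Case $c\not\equiv0$.** Then $u>0$ everywhere at early times, so $q$ is a quadratic form by Lemma 2.2. It is independent of the monotone directions and even in the others. Thus $q=Q_\beta$ with $0\le\beta_j\le\gamma_j$ for all $j\le n$. By (3.3), $\sum\beta_j\ge\sum\alpha_j-\varepsilon$. Hence $\beta_j\ge\alpha_j-n\varepsilon>0$ for $j<n$.

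These directions are therefore even, and $\xi^\infty=se_n$. We have $s\notin2\mathbb Z$, since $v$ vanishes near the origin. So direction $n$ is either monotone, or even with $s$ odd. In both cases $\beta_n=0$. Finally, the equation on $\{Q_\beta>0\}$ gives $c'=-\delta(\beta)$ for all $t<0$.

**Case $c\equiv0$.** Now $G(D^2q)=0$ on $\{q>0\}$. Suppose first that $q_j\equiv0$ in every monotone direction. Then $2q=\xi\cdot Dq\le2Q_\gamma$. If $q\not\equiv0$, let $\sigma\in(0,1]$ be the maximum of $q/Q_\gamma$ on the unit sphere. At a maximum point,
$$0=G(D^2q)\le G(\sigma D^2Q_\gamma)\le-\delta(\gamma)<0.$$
This is impossible, so $q\equiv0$.

Otherwise, after a reflection, $q_j\ge0$ and $q_j\not\equiv0$ for some $j$. By the strong maximum principle, $q_j>0$ on some component $\Omega$ of $\{q>0\}$. The graph over $\Omega$ is a minimal cone, with a connected smooth link $Y$ of finite volume. The functions $y_k=q_k/\sqrt2$ satisfy $\Delta_Yy_k=-(n-1)y_k$ and tend to zero at the boundary of $Y$.

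For $\eta>0$, the function $f=(\pm y_k-\eta)_+$ has compact support in $Y$. Integration by parts gives
$$\int_Yy_j^2\,|\nabla(f/y_j)|^2=\int_Y\big(|\nabla f|^2-(n-1)f^2\big)=(n-1)\eta\int_Yf .$$
Letting $\eta\to0$ shows that $y_k/y_j$ is locally constant where it is nonzero. It is therefore constant.

So on $\Omega$, the gradient $Dq$ is a positive multiple of a fixed unit vector $e$ whose $j$th component is positive. Then $D^2q$ is a multiple of $e\otimes e$, and the equation forces $D^2q=2e\otimes e$. Thus $q=(e\cdot\xi)^2$ on $\Omega$. Since $q=0$ on $\partial\Omega$, we get $\Omega=\{e\cdot\xi>0\}$. Monotonicity in $\xi_j$ gives $q=0$ on the other side. ∎

We shall use the following barrier estimate several times.

**Lemma 4.3.** *Let $u$ be a rescaling of $v$ or a limit solution, with operator $\mathcal H$. Let $R\ge2$, and let $I$ be an interval with minimum $-1$ and length at most $N$. Let $f$ be continuous on $\bar B_R\times I$, with*
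$$0\le f\le NR^{3/2},\qquad f(\cdot,-1)=0.$$
*Suppose that wherever $f>0$, we have $u>0$, $f$ is smooth, and $\mathcal Hf\le0$. Then $f\le CR^{-1/2}$ on $B_2\times I$, where $C=C(n,N)$. If also $f=0$ on $\{\xi_j\le0\}$, then $f\le CR^{-1/2}|\xi_j|$ on $B_1\times I$.*

*Proof.* For the first claim, compare $f$ with the supersolution $NR^{-1/2}(|\xi|^2+2n(t+1))$.

For the second, take $\xi^0\in B_1\cap\{\xi_j=0\}$. Since $\frac14I\le g^{-1}\le I$, the function $|\xi-\xi^0|^2+4n(\xi_j-\xi_j^2)$ is a nonnegative supersolution on $B_1(\xi^0)\cap\{\xi_j>0\}$. It is at least $1$ on the spherical boundary. Multiply it by the first bound, compare with $f$, and evaluate at $\xi^0+se_j$. ∎

## 5. The singular point and its tangent flow

Write $K_t\cap\mathbb Re_n=[-d(t),d(t)]e_n$. The function $d(t)<1$ is nondecreasing.

**Lemma 5.1.** *If $0<s<1$ and $v(se_n,T)=0$, then $d(t)\ge s-C(T-t)$ for some $C$ and all $t$ near $T$.*

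*Proof.* Choose $\rho$ so small that $D=\bar B_{2\rho}(se_n)\times[T-4\rho^2,T]$ lies in $(-1,1)^{n-1}\times(0,1)\times(0,T]$. On $\{v>0\}$,
$$\mathcal H|Dv|^2=-2\sum_jg^{kl}v_{jk}v_{jl}\le-2c_0^2 .$$
Put $c_1=2c_0^2/(2n+1)$ and $\eta=c_1\rho^2/2$.

We have $v_n>0$ on $D\cap\{v>0\}$. For $t<T$ this was shown in Step 1 of Proposition 3.1. At $t=T$ it follows from Lemma 2.2 and the strong maximum principle.

The set $D\cap\{|Dv|^2\ge\eta\}$ is a compact subset of $\{v>0\}$. So for large $N$ we have $Nv_n-|Dv|^2\ge-\eta$ on $D$. Hence, for $t<T$,
$$f:=Nv_n+\tfrac\eta2v_t-|Dv|^2\ge-2\eta\quad\text{on }D.$$

Fix $(\xi^1,t_1)\in B_\rho(se_n)\times(T-\rho^2,T)$. The continuous function $f+c_1(|\xi-\xi^1|^2+t_1-t)$ is a supersolution on $\{v>0\}$. In the cylinder $\bar B_\rho(\xi^1)\times[t_1-\rho^2,t_1]$, it is nonnegative on $\{v=0\}$ and on the parabolic boundary. Therefore $f(\xi^1,t_1)\ge0$.

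Thus $v$ is nondecreasing in the spacetime direction $(Ne_n,\eta/2)$ near $(se_n,T)$. Following this direction backwards from $(se_n,T)$ proves the lemma. ∎

By Lemma 5.1, a tangent solution at $se_n$ with $0<|s|<1$ vanishes at $(0,-1)$, so it is not a pair solution. By Lemma 4.2, pair solutions can therefore occur as tangent solutions only at $e_n$, modulo periods.

Now consider any point $\xi$ at time $T$.

* If $v(\xi,T)>0$, Lemma 2.2 bounds the curvature over a neighbourhood of $\xi$.
* If some tangent solution at $\xi$ is a half-space solution, Lemma 4.1 does the same.
* If some tangent solution at $\xi$ is zero, then by (4.1) no part of the flow lies over a neighbourhood of $\xi$ at late times.

Since $T<\infty$, the curvature is unbounded. We conclude that **$z_*$ is the only singular point, $v(e_n,T)=0$, and every tangent solution at $e_n$ is a pair solution.**

By (3.4), $v(se_n,T)=0$ for $0\le s\le1$. So Lemma 5.1 gives the first of the following limits. The second holds because pair solutions are everywhere positive at $t=-1$:
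$$d(t)\to1,\qquad\frac{1-d(t)}{\sqrt{T-t}}\to\infty\qquad\text{as }t\to T.\tag{5.1}$$

**Proposition 5.2.** *All limit solutions based at $e_n$ that are pair solutions have the same angle vector $\beta=\beta(\alpha)$. The map $\alpha\mapsto\beta(\alpha)$ is continuous on $\mathcal B$.*

*Proof.* Fix $\alpha$, a tangent solution $Q_\beta+\delta(\beta)|t|$ at $e_n$, and $\eta>0$. Given $R$, we can choose $r$ so small that $u=r^{-2}v(e_n+r\xi,T(\alpha)+r^2t)$ satisfies $u(0,-1)<2$ and, on $\bar B_R\times\{-1\}$,
$$u>0,\qquad u_t>-\delta(\beta)-\eta,\qquad u_{jj}<\mu(\beta_j)+\eta\quad(j<n).$$

Let $\tilde v$ be the solution with a nearby parameter $\tilde\alpha$, and rescale it by the same formula to get $\tilde u$. By smooth dependence up to time $T(\alpha)-r^2$, the same strict inequalities hold for $\tilde u$. By (3.5), its remaining lifetime after $t=-1$ is at most $2/\varepsilon$.

Apply Lemma 4.3 to
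$$\big(-\tilde u_t-\delta(\beta)-\eta\big)_+\qquad\text{and}\qquad\big(\tilde u_j-(\mu(\beta_j)+\eta)\xi_j\big)_+\mathbf 1_{\{\xi_j>0\}} .$$
The constant in that lemma depends only on $n$ and $\varepsilon$. So if $R$ was chosen large, then
$$\tilde v_t\ge-\delta(\beta)-2\eta,\qquad\xi_j\tilde v_j\le(\mu(\beta_j)+2\eta)\xi_j^2\quad(j<n)$$
on $B_r(e_n)\times[T(\alpha)-r^2,T(\tilde\alpha))$.

Consider any pair solution of $\tilde v$ based at $e_n$, with angles $\tilde\beta$. Its directions $j<n$ are even, so both inequalities pass to the limit. They give
$$\sum_j\tilde\beta_j\ge\sum_j\beta_j-2\eta,\qquad\mu(\tilde\beta_j)\le\mu(\beta_j)+2\eta .$$
Since $\mu'\ge1$, these imply $|\tilde\beta_j-\beta_j|\le2n\eta$. Taking $\tilde\alpha=\alpha$ proves uniqueness. The general case proves continuity. ∎

By Lemma 4.2, the continuous map $\alpha\mapsto\alpha^0+\alpha-\beta(\alpha)$ sends $\mathcal B$ into itself. By Brouwer's theorem it has a fixed point, and at that point
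$$\beta(\alpha)=\alpha^0 .$$
We fix this parameter from now on, and write $\beta=\alpha^0$ and $\delta=\delta(\beta)$. For $t<0$, the double of $Q_\beta+\delta|t|$ is $\Pi_\beta\cup\overline{\Pi_\beta}$. This proves part 1 of the Theorem.

## 6. The Type II blow-ups

Let $\hat V$ be the potential of $\Sigma_\beta$.

**Proposition 6.1.** *Let $u$ be a limit solution based at $e_n$, with $t_i<T$ and $\xi^i\in\partial\{v(\cdot,t_i)>0\}$. After passing to a subsequence, one of the following holds.*

(a) *The curvature of $\mathcal D(v^i)$ tends to zero locally uniformly on $\mathbb C^n\times(-\infty,0]$.*

(b) *$u$ is independent of $\xi_n$, and is a positive quadratic polynomial in $\xi$ at all sufficiently early times.*

(c) *Up to translation, rescaling and reflection in $\xi_n$, we have $u=\hat V(\xi-te_n/\sqrt2)$.*

*Proof.* By (4.1), no blow-down of $u$ is zero. Suppose some blow-down is a half-space solution. Then $S_{R_i}v^i$ subconverges to it for suitable $R_i\to\infty$, and Lemma 4.1 gives (a).

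Otherwise, Lemma 4.2 and Proposition 5.2 give
$$S_\rho u\to Q_\beta+\delta|t|\qquad\text{as }\rho\to\infty,\tag{6.1}$$
smoothly on compact subsets of $\{t<0\}$. In particular, the directions $j<n$ are even. Translate so that $c_j=0$ in every even direction. This does not affect (6.1). Now $u$ is nondecreasing in $|\xi_j|$ for $j<n$.

If $u_n\equiv0$, then $u(\xi,t)\ge u(0,t)>0$ at early times, and Lemma 2.2 gives (b).

**Step 1: if direction $n$ is even, then $u_n\equiv0$.** Fix $\eta$ and $R$. For large $\rho$, (6.1) gives $|(S_\rho u)_{nn}|\le\eta$ on $\bar B_R\times\{-1\}$. Apply Lemma 4.3 to
$$\big(|(S_\rho u)_n|-\eta\xi_n\big)_+\mathbf 1_{\{\xi_n>0\}} .$$
It gives $|u_n|\le(\eta+CR^{-1/2})|\xi_n|$ on $\mathcal C_\rho$. Let $\rho\to\infty$, and then let $\eta\to0$ and $R\to\infty$.

After a reflection, we may therefore assume that $h=u_n\ge0$ and $h\not\equiv0$.

**Step 2: $u$ is a travelling wave.** Put $m(R)=\sup_{\mathcal C_R}h$. By (3.8), $m(R)\le C(1+R)$. So we can choose $R_k\ge k$ maximizing $R^{-3/2}m(R)$ on $[k,\infty)$. The functions $h^k=h(R_k\xi,R_k^2t)/m(R_k)$ satisfy
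$$\sup_{\mathcal C_1}h^k=1,\qquad0\le h^k\le R^{3/2}\ \text{ on }\mathcal C_R\quad(R\ge1).$$

By (6.1), a subsequence converges smoothly on $\{t<0\}$ to a solution of a constant-coefficient heat equation. The growth bound and interior derivative estimates force this solution to be affine in $\xi$ and independent of $t$. Being nonnegative, it is a constant $\ell\in[0,1]$. Hence
$$f^k:=\frac{u_n(R_k\xi,R_k^2t)}{m(R_k)}+\frac\ell\delta\,u_t(R_k\xi,R_k^2t)\longrightarrow0$$
locally uniformly on $\{t<0\}$.

We claim that $f^k\to0$ uniformly on $\mathcal C_1\cap\{S_{R_k}u>0\}$. Fix $\eta$ and $R$, and take $k$ so large that $|f^k|<\eta$ on $\bar B_R\times\{-1\}$.

Since $u_t$ is not yet known to be continuous, we first replace $u$ by its approximants $v^i$ in the definition of $f^k$, keeping $R_k$ and $m(R_k)$ fixed. The resulting function $f^{k,i}$ is continuous. It vanishes on the zero set and solves the linearized equation elsewhere. For large $i$, Lemma 4.3 applies to $(|f^{k,i}|-\eta)_+$, with $N$ depending only on $\varepsilon$. Letting $i\to\infty$ gives
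$$|f^k|\le\eta+CR^{-1/2}\quad\text{on }\mathcal C_1\cap\{S_{R_k}u>0\}.$$
This proves the claim.

Because $\sup_{\mathcal C_1}h^k=1$, the claim implies $\ell>0$. It also implies that
$$\frac{u_n}{m(R_k)}+\frac\ell\delta\,u_t\to0$$
at each fixed point of $\{u>0\}$. Since $u_t\not\equiv0$, the numbers $m(R_k)$ have a finite positive limit. Thus $u_t=-\kappa u_n$ on $\{u>0\}$ for some $\kappa>0$. The same identity holds almost everywhere on $\{u=0\}$, so
$$u=V(\xi-\kappa te_n).$$
After rescaling, we may assume $\kappa=1/\sqrt2$.

**Step 3: asymptotics of $V$.** By (6.1) and monotonicity in $|\xi_j|$, there is $s_0$ such that $V>0$ on $\{\xi_n\ge s_0\}$. Put
$$E=2e^{-\kappa(\xi_n-\kappa t-s_0)}.$$
Then $\mathcal HE=\kappa^2(1-g^{nn})E\ge0$.

Since $|u_t+\delta|\le\frac\pi2$, the function $f=(|u_t+\delta|-E)_+$ vanishes near $\{\xi_n-\kappa t\le s_0\}$. It is therefore continuous and bounded, and it is a subsolution where it is positive. Given $\eta$ and $R$, (6.1) lets us apply Lemma 4.3 to $(f(\rho\xi,\rho^2t)-\eta)_+$ for all large $\rho$. As in Step 1, we obtain $f\equiv0$. Hence
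$$|V_n-\sqrt2\,\delta|\le Ce^{-\kappa\xi_n}\qquad\text{for }\xi_n\ge s_0 .$$

So $V-\sqrt2\delta\xi_n$ converges uniformly to a function $V^\infty(\xi')$ as $\xi_n\to\infty$. Lemma 2.2 gives $|D^3V|\le C/(\xi_n-s_0)$, so $V^\infty$ is a polynomial of degree at most two. It is even in each variable. Evaluating (6.1) at $(\xi',0,-1)$ shows that its quadratic part is $Q_\beta$.

By Lemma 2.3(b), and because $\delta>0$, we can now translate $V$ in the $\xi_n$-direction so that
$$f:=V-\hat V\to0\quad\text{as }\xi_n\to+\infty,\ \text{uniformly in }\xi'.$$

**Step 4: comparison.** Both $V$ and $\hat V$ are $C^{1,1}$. For each of them, $G(D^2\,\cdot)+\kappa\,\partial_n(\cdot)$ vanishes on the positivity set and equals $-\frac\pi2$ almost everywhere on the zero set. On $\{f>0\}$ we have $V>0$. Subtracting the two expressions gives
$$a^{kl}f_{kl}+\kappa f_n\ge0\quad\text{a.e. on }\{f>0\},\qquad\tfrac14I\le(a^{kl})\le I .$$

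Let $b=e^{-\kappa\xi_n/2}\sum_{j<n}\cosh(\kappa\xi_j/4)$. Applying the operator to each exponential in $b$ gives
$$a^{kl}b_{kl}+\kappa b_n\le\big(\tfrac1{16}+\tfrac14-\tfrac12\big)\kappa^2b<0 .$$
On a half-space $\{\xi_n\le s\}$, the function $b$ grows exponentially, while $f$ grows at most quadratically. The maximum principle for strong solutions [GT, Theorem 9.1] therefore gives, for every $\eta>0$,
$$f\le\sup_{\{\xi_n=s\}}|f|+\eta b\qquad\text{on }\{\xi_n\le s\}.$$
Letting $\eta\to0$ and then $s\to\infty$ gives $V\le\hat V$. Interchanging the two functions gives $V=\hat V$, which is (c). ∎

### Proof of part 2 of the Theorem

Let $p_*$ be the point of $\Gamma$ on the positive $p_n$-axis. By symmetry and (5.1), $F_t(p_*)=\sqrt2\,d(t)e_n\to z_*$.

Consider the ratio $r^{-2}v((d(t)+r)e_n,t)$. It tends to $1$ as $r\to0$, because the exterior value of $v_{nn}$ at $d(t)e_n$ is $2$. At $r=1-d(t)$ it is at most $2(T-t)/(1-d(t))^2$, which tends to zero by (5.1). So for $t$ near $T$ there is $r(t)\in(0,1-d(t))$ at which the ratio equals $\frac12$.

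Given $t_i\to T$, form a limit solution with $\xi^i=d(t_i)e_n$ and $r_i=r(t_i)$. It satisfies $u(0,0)=0$ and $u(e_n,0)=\frac12$. This excludes case (b) of Proposition 6.1. In case (a), $v^i_{nn}(\cdot,0)$ would tend to $2$ uniformly on the segment from $0$ to $e_n$, giving $u(e_n,0)=1$. So case (c) holds.

The limit is even in $\xi'$, has the origin on its free boundary at time $0$, and is positive at $(e_n,0)$. Its double is therefore $\lambda\Sigma_\beta+(t/\lambda)e_n$ for some $\lambda>0$. By Lemma 4.1 the convergence is smooth. The mean curvature of $\Sigma_\beta$ at the origin is $e_n$, so $r_ik(t_i)\to1/\lambda$.

Since the sequence $t_i$ was arbitrary, $k(t)\to\infty$ and the convergence in part 2 holds for $\tau\le0$.

The speed of the tip is constant in the limit flow. Smooth convergence therefore gives $k'/k^3\to0$, that is, $(k^{-2})'\to0$. As $k^{-2}\to0$, it follows that $k(t)^{-2}=o(T-t)$.

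Finally, fix $\tau_0>0$ and put $t'=t+\tau_0k(t)^{-2}$. Then $t'<T$ for $t$ near $T$, and $k(t')/k(t)\to1$. Applying the convergence at time $t'$ extends it to $\tau\le\tau_0$. ∎

### Proof of part 3 of the Theorem

Let $(p_i,t_i,r_i)$ define a blow-up limit. Conjugation preserves both the flow and $\Sigma_\beta$, so we may assume $p_i\in M^+$. By part 1, the $\xi$-coordinate of $F_{t_i}(p_i)$ tends to $e_n$, modulo periods. By Lemma 2.2 and $v_t\le0$, it lies within distance $Cr_i$ of a point $\xi^i\in\partial\{v(\cdot,t_i)>0\}$. Apply Proposition 6.1 with these points and scales.

Case (a) is impossible, because the rescaled curvature at $p_i$ is one. In case (b), the blow-up limit is flat at early times. It is complete and has bounded curvature on compact time intervals, so the maximum principle for $|A|^2$ keeps it flat. This is again impossible. Hence (c) holds, and Lemma 4.1 identifies the blow-up limit. ∎

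**Remark (the teardrops).** For $t<T$, the two sheets of the flow meet at $z_*$, since $Dv(e_n,t)=0$. The double over the segment $[d(t),2-d(t)]e_n$ is a figure eight in the complex line $\{z_1=\dots=z_{n-1}=0\}$. Its two lobes are holomorphic teardrops with a corner at $z_*$. Each has area
$$2\int y_n\,dx_n=2v(e_n,t)=(2\delta+o(1))(T-t).$$
So the singularity forms exactly when these teardrops collapse, with a copy of $\Sigma_\beta$ at the tip of each. This is the mechanism Joyce proposed.

## References

[Ca] L. Caffarelli, *The obstacle problem revisited*, J. Fourier Anal. Appl. 4 (1998).

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer.

[Hu] G. Huisken, *Asymptotic behavior for singularities of the mean curvature flow*, J. Differential Geom. 31 (1990).

[HY] H. Yuan, *Classification of Lagrangian translators with a two-plane blow-down*, arXiv:2612.14309.

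[IJO] Y. Imagi, D. Joyce, J. Oliveira dos Santos, *Uniqueness results for special Lagrangians and Lagrangian mean curvature flow expanders in $\mathbb C^m$*, Duke Math. J. 165 (2016).

[JLT] D. Joyce, Y.-I. Lee, M.-P. Tsui, *Self-similar solutions and translating solitons for Lagrangian mean curvature flow*, J. Differential Geom. 84 (2010); arXiv:0801.3721.

[Jo] D. Joyce, *Conjectures on Bridgeland stability for Fukaya categories of Calabi–Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow*, EMS Surv. Math. Sci. 2 (2015).

[LN] J. Lotay, A. Neves, *Uniqueness of Lagrangian self-expanders*, Geom. Topol. 17 (2013).

[LO] J. Lotay, G. Oliveira, *Neck pinch singularities and Joyce conjectures in Lagrangian mean curvature flow with circle symmetry*, arXiv:2305.05744.

[LSS] J. Lotay, F. Schulze, G. Székelyhidi, *Ancient solutions and translators of Lagrangian mean curvature flow*, Publ. Math. IHÉS 140 (2024); arXiv:2204.13836.

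[Ne] A. Neves, *Singularities of Lagrangian mean curvature flow: zero-Maslov class case*, Invent. Math. 168 (2007).

[NY] T. A. Nguyen, Y. Yuan, *A priori estimates for Lagrangian mean curvature flows*, Int. Math. Res. Not. 2011, no. 19.

[SS] M. Stolarski, W.-B. Su, *Finite-time singularities of Lagrangian mean curvature flow with quantitatively precise dynamics*, arXiv:2607.03152.

[Sz] G. Székelyhidi, *Generic neck pinch singularities along 2D Lagrangian mean curvature flow*, arXiv:2602.15771.

[TTW] C.-J. Tsai, M.-P. Tsui, M.-T. Wang, *Mean curvature flows of two-convex Lagrangians*, J. Differential Geom. 128 (2024).

[Wa] M.-T. Wang, *Mean curvature flow of surfaces in Einstein four-manifolds*, J. Differential Geom. 57 (2001).

[Wh] B. White, *A local regularity theorem for mean curvature flow*, Ann. of Math. 161 (2005).

[Wo] A. Wood, *Singularities of equivariant Lagrangian mean curvature flow*, Comm. Anal. Geom. 32 (2024).

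[Yu] Y. Yuan, *A Bernstein problem for special Lagrangian equations*, Invent. Math. 150 (2002).
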